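# The Obukhov–Corrsin law at the critical exponent for a deterministic incompressible flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge2$ and $\alpha\in(0,1)$ we construct a deterministic, time-periodic, divergence-free field $u\in C^\alpha(\mathbb R\times\mathbb T^d)$ whose passive scalars obey the laws of scalar turbulence, uniformly in the diffusivity, the initial time and the datum. The variance dissipated in any time interval is comparable to the second-order structure function at the corresponding Richardson scale. This gives the Obukhov–Corrsin law, including the $k^{-5/3}$ spectrum summed over shells, with no loss in the exponent and no logarithmic correction. For any prescribed $\beta<(1-\alpha)/2$, integrable data instantly become $C^\beta$. Richardson's law holds from every point of space-time. The solution operators converge as the diffusivity vanishes. A parameter in the construction produces anomalous scaling exponents that saturate the intermittent Obukhov–Corrsin bound.

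## 1. Introduction

Let $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, with normalized measure. Given a divergence-free field $u$, write $\theta(t)=T^\kappa_{s,t}f$ for the solution of
$$\partial_t\theta+u\cdot\nabla\theta=\kappa\Delta\theta,\qquad \theta(s)=f .$$
The associated particles solve $dX_t=u(t,X_t)\,dt+\sqrt{2\kappa}\,dW_t$. Define the structure functions and the Richardson scale by
$$S_q(f,r)=\frac1{|B_r|}\int_{B_r}\|f(\cdot+z)-f\|_q^q\,dz,\qquad \rho_\kappa(h)=\big(h^{2/(1-\alpha)}+\kappa h\big)^{1/2}.$$
For a turbulent velocity of regularity $\alpha$, the theories of Richardson, Obukhov and Corrsin make three predictions as $\kappa\to0$. Dissipation persists at all times, particles separate by $\rho_\kappa(h)$ in time $h$, and $S_2(\theta,r)\sim r^{1-\alpha}$.

### Previous results

Anomalous dissipation at a single singular time was constructed in [DEIJ], and with almost critical scalar regularity in [CCS, EL]. The strongest later results are the following.

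* **Hess-Childs and Rowan [HR]** construct, for every $\alpha$, a deterministic field with Richardson dispersion and with regularization into $L^2_tH^{c(1-\alpha)^2}$. Both hold from one distinguished initial time. They ask [HR, §1.2] for a field with sharp regularization and Richardson dispersion from every initial time, ideally up to the regularity allowed by the intermittent bound of [DDII].
* **Armstrong and Vicol [AV]** obtain anomalous dissipation by iterated homogenization. **Burczak, Székelyhidi and Wu [BSW]** add uniform $C^\beta$ bounds, $\beta<(1-\alpha)/2$, for data in $H^{1+\beta'}$ with $\beta'>\beta$. Both works require $\alpha<1/3$ and a special sequence of diffusivities.
* **Fefferman and Mayboroda [FM]** prove Richardson's law and anomalous dissipation for a time-homogeneous random field, for every $\alpha$. For that model, **De Lellis [DL]** proves $L^2_tH^\beta$ bounds for $\beta<(1-\alpha)/2$. These estimates hold in expectation over the velocity.
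* For the white-in-time Kraichnan model, sharp regularization in mean square is known [GGM, DGP, R]. Rowan [R] derives the spectrum up to logarithms. Quenched Hölder regularization is proved in [ABK] for random fields of regularity close to $-1$.

### Results

We write $X\asymp Y$ if $cY\le X\le CY$.

**Theorem 1.** *Let $d\ge2$, $0<\alpha<1$ and $0<\beta<(1-\alpha)/2$. There is a divergence-free $u\in C^\alpha(\mathbb R\times\mathbb T^d)$, $1$-periodic in time, with the following properties. Let $\kappa\in(0,1]$, $s\in\mathbb R$, $h\in(0,1]$, and put $T=T^\kappa_{s,s+h}$, $\rho=\rho_\kappa(h)$. All constants are independent of $\kappa,s,h$ and the data.*

**(a) Dissipation law.** *For every $f\in L^2$,*
$$\|f\|_2^2-\|Tf\|_2^2\asymp S_2(f,\rho).$$

**(b) Hölder regularization.** *For $1\le q\le\infty$,*
$$\|Tf\|_\infty+\rho^\beta[Tf]_{C^\beta}\le C\rho^{-d/q}\|f\|_q .$$

**(c) Richardson's law.** *If $X,Y$ start from $x,y$ at time $s$ and have independent noises, then*
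$$\mathbb E\operatorname{dist}(X_{s+h},Y_{s+h})^2\asymp\operatorname{dist}(x,y)^2+\kappa h+h^{2/(1-\alpha)} .$$

**(d) Selection.** *There are operators $T^0_{s,t}$ such that*
$$\|T^\kappa_{s,s+h}-T^0_{s,s+h}\|_{L^2\to L^2}\le C\big(\kappa\,h^{-\frac{1+\alpha}{1-\alpha}}\big)^c .$$
*They produce weak solutions of the transport equation, and they satisfy (a) and (b) with $\kappa=0$.*

By (a), every mean-zero solution loses at least a fraction $ch^{2/(1-\alpha)}$ of its variance in every interval of length $h$, for every $\kappa$. The range of $\beta$ is optimal up to the endpoint. Indeed, (a) and (b) make $\|\theta(t)\|_2^2$ Hölder continuous with exponent $2\beta/(1-\alpha)$, and this exponent cannot exceed $1$. In $L^2$ the endpoint itself is attained.

**Corollary 2 (Obukhov–Corrsin law).** *Let $f\in L^2$ have mean zero, and let $\kappa\in[0,1]$.*

*(i) For all $s$ and all $r\le1$,*
$$\int_s^\infty S_2(T^\kappa_{s,t}f,r)\,dt\le Cr^{1-\alpha}\|f\|_2^2 .$$

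*(ii) Let $\Theta(t)=\int_{-\infty}^tT^\kappa_{s,t}f\,dW_s$, with $W$ a scalar Brownian motion, be the statistically periodic state sustained by the source $f\,dW$. There is $r_0=r_0(f)>0$ such that, for $r\le r_0$,*
$$\int_0^1\mathbb E\,S_2(\Theta(t),r)\,dt\asymp\|f\|_2^2\,\min\{r^{1-\alpha},\,r^2/\kappa\}.$$
*Moreover, there is a constant $C_0$ such that, for $r_0^{-1}\le R\le\kappa^{-1/(1+\alpha)}$,*
$$\sum_{R/C_0\le|\xi|\le C_0R}\ \int_0^1\mathbb E|\widehat\Theta(t,\xi)|^2dt\asymp\|f\|_2^2\,R^{\alpha-1}.$$

For $\alpha=1/3$ this is the $k^{-5/3}$ spectrum, summed over shells.

For higher moments, set
$$\zeta_q(\gamma)=(1-\alpha)\Big(1+\frac{\gamma(q-2)}2\Big).$$
The dimensional prediction is $\zeta_q(1)=q(1-\alpha)/2$.

**Theorem 3 (anomalous scaling).** *Let $0<\gamma_-<\gamma_+<1$. The field of Theorem 1, with $\beta=\gamma_-(1-\alpha)/2$, can be chosen so that the following holds for every $\theta(t)=T^0_{s,t}f$ with $f\in L^2$.*

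*(i) The measure $-d\|\theta(t)\|_2^2$ on $(s,\infty)$ is carried by a set of Hausdorff dimension at most $\gamma_+$. It vanishes on sets of dimension less than $\gamma_-$.*

*(ii) Suppose $s<t_1<t_2$, $\theta(t_1)$ is not constant, and $2\le q<\infty$. Then, for small $r$, with constants independent of $r$,*
$$c\,r^{\zeta_q(\gamma_+)}\le\int_{t_1}^{t_2}S_q(\theta(t),r)\,dt\le C\,r^{\zeta_q(\gamma_-)} .$$

De Rosa, Drivas, Inversi and Isett [DDII, Cor. 5.4] proved the following for $u\in L^\infty_tC^\alpha_x$. If $\theta\in L^q_tB^{\beta'}_{q,\infty}$ has a nonzero dissipation measure carried by a space-time set of dimension $d+\gamma$, then $q\beta'\le\zeta_q(\gamma)$. They left sharpness open, and [HR] proved it for $\gamma=0$, $d=2$. Theorem 3 proves it for all $\gamma\in(0,1)$.

The field is constructed for the purpose. It depends on $\beta$, and we do not claim that it solves a fluid equation.

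### The method

A block of the flow at one scale consists of many short, strong sinusoidal shears, called kicks, separated by blocks of the next finer scale. The finer blocks randomize the phase at which a particle meets each kick. The kicks therefore act as independent steps of a random walk, whose law hardly depends on the finer scales. We show that passing from one scale to the next is a contraction in a suitable bilinear norm. This allows a fixed ratio between scales, which gives exact exponents, and it also gives selection.

During a kick we switch off a bounded number of the next finer scales. This removes the restriction $\alpha<1/3$. All still finer scales keep running and are carried by the kick, so there are no quiet time intervals.

Several ingredients are borrowed. Carrying fine scales by coarse ones comes from [AV] and from convex integration. Separating scales in time, and interpolating between Markov operators, are used in [HR]. The Bessel expansion for noisy kicked maps is familiar from [RW]. The iteration in §5 is in the spirit of [AL], and identity (6.5) is the fluctuation–dissipation relation of [DE].

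## 2. Notation

For $r>0$ let
$$\omega_p(f,r)=\inf_g\big(\|f-g\|_p+r\|\nabla g\|_p\big),\qquad |f|_r^2=\sum_\xi\min(1,r^2|\xi|^2)\,|\hat f(\xi)|^2 .$$
By Plancherel, $|f|_r\asymp\omega_2(f,r)\asymp S_2(f,r)^{1/2}$.

Both seminorms are nondecreasing in $r$, and nonincreasing after division by $r$. They are bounded by the corresponding Lebesgue norm and are not increased by convolution with a probability measure. Composition with a volume-preserving diffeomorphism $Z$ multiplies them by at most $C\operatorname{Lip}Z$.

For an operator $E$, let $[E]_r$ be the least constant such that
$$|\langle Ef,g\rangle|\le[E]_r\,|f|_r\,|g|_r .$$
Then $[E^*]_r=[E]_r$ and $\|Ef\|_2\le[E]_r|f|_r$.

A *Markov operator* is an operator $Ef(x)=\mathbb Ef(Y_x)$ that preserves integrals. It is a contraction on every $L^p$. It has *range $R$* if $\mathbb E\operatorname{dist}(x,Y_x)\le R$ for all $x$. The operators $T^\kappa_{s,t}$ are Markov, by the representation through backward stochastic characteristics.

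**Lemma 2.1.** *Let $d+1<p<\infty$, and let $E,E'$ be Markov operators.*

*(i) If $E$ has range $R$, then $\|Ef-f\|_p\le C\omega_p(f,R)$.*

*(ii) Suppose $E,E'$ have range $nr$ with $n\ge1$, and $\|(E-E')f\|_2\le\delta|f|_r$ for all $f$, with $\delta\le1$. Then $\|(E-E')f\|_p\le Cn\delta^{1/p}\omega_p(f,r)$.*

*Proof.* Let $\mathcal M$ be the maximal operator. Morrey's inequality gives
$$|g(x)-g(y)|\le C\operatorname{dist}(x,y)\big(\mathcal M|\nabla g|^{d+1}(x)\big)^{1/(d+1)}.$$
Hence $\|Eg-g\|_p\le CR\|\nabla g\|_p$, which implies (i).

The operators $E-E'$ and $r^{-1}(E-E')\Delta^{-1}\operatorname{div}$ have norm at most $\delta$ on $L^2$. By (i) and the boundedness of the Riesz transforms, they have norm at most $Cn$ on $L^{2p}$. By Riesz–Thorin they have norm at most $Cn\delta^{1/p}$ on $L^p$. Apply the first to $f-g$ and the second to $r\nabla g$. ∎

## 3. The velocity field

### Parameters

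We prove Theorems 1 and 3 together. Fix $0<\gamma_-<\gamma_+<1$ with $\beta=\gamma_-(1-\alpha)/2$. Put
$$\gamma=\tfrac12(\gamma_-+\gamma_+),\qquad \mu=\tfrac1{40}(\gamma_+-\gamma_-).$$
Fix integers
$$p\ge\frac d{\mu(1-\alpha)},\quad b\ge\frac2{1-\alpha},\quad a=p(b+3),\quad m=a+b+1,\quad k\ge1+\frac{5(m+4b+1)}\mu .$$
The last parameter, $n$, is a sufficiently large multiple of $d$. **In §§3–5, the constants $c,C$ may depend on the parameters above, but not on $n$, on $\kappa$, or on the scale.** Set
$$L=n^{(1-\gamma)/2},\quad H=n^\mu,\quad M=n^m,\quad\varepsilon=n^{-a},\quad\eta=\varepsilon/n .$$
Let $N>0$ solve
$$(2n+2)N^{-1}+nMN^{-k}=1,\tag{3.1}$$
and put $\lambda=N^{1/(1-\alpha)}$. The time, length, kick amplitude and kick frequency of level $j\ge0$ are
$$\tau_j=N^{-j},\qquad\sigma_j=\lambda^{-j},\qquad D_j=\sigma_j/\sqrt n,\qquad\nu_j=\lceil L/\sigma_{j+1}\rceil .$$
Thus $\tau_j=\sigma_j^{1-\alpha}$. The strain $D_j\nu_j$ is at most
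$$A:=2L\lambda/\sqrt n .$$
Finally put $\Lambda=nMA^4$. For large $n$ we have the following inequalities, which we use freely:
$$2n\le N\le3n,\quad 2N\le\lambda\le n^b,\quad L^2\le A\le\lambda,\quad A/M\le\eta,\quad\eta^{-1}\le\Lambda,\quad\Lambda^5\le H^{k-1}.$$

### Blocks and kicks

The *blocks of level $0$* are the intervals $[i,i+1]$, $i\in\mathbb Z$. A block $I$ of level $j$ has length $\tau_j$. It is divided, from left to right, into
$$I_0,\quad(I_1^-,J_1,I_1^+),\ \dots,\ (I_n^-,J_n,I_n^+),\quad I_{n+1}.$$
The $2n+2$ intervals $I_0,I_i^\pm,I_{n+1}$ are blocks of level $j+1$, the *ordinary children* of $I$. The intervals $J_i$ are *kicks* of level $j$. Each kick is divided into $M$ blocks of level $j+k$, called *fillers*, which also count as children of $I$. By (3.1) the lengths add up.

Each block carries a smooth divergence-free *ambient field* $w_I$. It also carries a *frame* $\Phi_I(t)$, $t\in I$: a family of volume-preserving diffeomorphisms with $\partial_t\Phi_I=w_I\circ\Phi_I$. At level $0$ we take $w_I=0$ and $\Phi_I=\mathrm{id}$. Ordinary children inherit both by restriction.

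Fix $0\le\chi\in C_c^\infty(0,1)$ with integral $1$. Let $\chi_J$ be its rescaling to $J$, again with integral $1$. For the kick $J=J_i$ of $I$, reading coordinate indices modulo $d$, define
$$v_J(t,x)=\chi_J(t)\,D_j\sin(\nu_jx_{i+1})\,\mathbf e_i,\qquad u_J=(\nabla\Phi_I\,v_J)\circ\Phi_I^{-1}.$$
For a filler $I'\subset J$, let $w_{I'}=w_I+u_J$, and let $\Phi_{I'}$ be the flow of $w_{I'}$ that equals the identity at the midpoint of $I'$.

The velocity field is the sum over all kicks,
$$u=\sum_Ju_J .$$
On a block $I$ we have $w_I=\sum_{J\supset I}u_J$ and $u-w_I=\sum_{J\subset I}u_J$.

**Lemma 3.1.** *The field $u$ is divergence-free, $1$-periodic in time, and belongs to $C^\alpha(\mathbb R\times\mathbb T^d)$. On a block $I$ of level $j$,*
$$|\nabla\Phi_I^{\pm1}-\mathrm{Id}|+\tau_j|\nabla w_I|\le C\eta,\qquad\int_I\|u-w_I\|_\infty\,dt\le C\sqrt n\,\sigma_j .\tag{3.2}$$

*Proof.* We show by induction that, for a kick $J$ of level $j$, the field $u_J(t,\cdot)$ extends holomorphically to $|\operatorname{Im}z|<2/\nu_j$, where it is bounded by $CD_j/|J|$. Cauchy's estimate then gives $|\nabla u_J|\le CA/|J|$ on $|\operatorname{Im}z|<1/\nu_j$. The claim is clear when the frame is the identity.

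Suppose it holds for $J$ and for all kicks containing $J$, and let $I'\subset J$ be a filler. The lengths of these kicks grow geometrically. Hence $|I'|\,|\nabla w_{I'}|\le CA/M\le C\eta$ on $|\operatorname{Im}z|<1/\nu_j$. Since $w_{I'}$ is real at real points, we also have $|I'|\,|\operatorname{Im}w_{I'}(z)|\le C\eta|\operatorname{Im}z|$.

By Gronwall's inequality, the maps $\Phi_{I'}^{\pm1}$ are holomorphic on $|\operatorname{Im}z|<1/(2\nu_j)$. There they at most double $|\operatorname{Im}z|$, and $|\nabla\Phi_{I'}^{\pm1}-\mathrm{Id}|\le C\eta\le\frac12$.

A kick $J'$ that uses this frame has level $j'\ge j+k$, so $2/\nu_{j'}\le1/(2\nu_j)$. With $\Psi=\Phi_{I'}^{-1}$ we have $u_{J'}=(\nabla\Psi)^{-1}\,v_{J'}\circ\Psi$. This proves the claim for $J'$ with the fixed constant $2\|\chi\|_\infty\cosh4$. The induction closes, and the first bound in (3.2) follows.

The block $I$ contains at most $nN^{l-j}$ kicks of level $l\ge j$, and each contributes at most $CD_l$ to the integral in (3.2). Summing over $l$ gives the second bound.

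Finally, $u_J=\chi_Jz$, where $\partial_tz+w_I\cdot\nabla z=z\cdot\nabla w_I$. Kicks of the same level are disjoint. So the sum $u^{(j)}$ of the level-$j$ kicks satisfies
$$|u^{(j)}|\le C(n)\sigma_j^\alpha,\qquad|\nabla_{t,x}u^{(j)}|\le C(n)\sigma_j^{\alpha-1}.$$
Since $\sum_j\min(\sigma_j^\alpha,r\sigma_j^{\alpha-1})\le C(n)r^\alpha$, we get $u\in C^\alpha$. ∎

**Time reversal.** The field $-u(-t,x)$ arises from the same construction, with $\chi$ reflected and with the signs and the order of the kicks reversed. No argument below is affected by these changes. Every estimate for $T^\kappa_{s,t}$ therefore also holds for its adjoint.

### Operators in the moving frames

Fix $\kappa\in(0,1]$ and put $r_j=\rho_\kappa(\tau_j)=(\sigma_j^2+\kappa\tau_j)^{1/2}$. Then
$$\lambda^{-1}\le r_{j+1}/r_j\le N^{-1/2}\le H^{-1}.$$
For $s\le t$ in a block $I$ of level $j$, let $T^I_{s,t}$ be the operator that maps $\theta(s)\circ\Phi_I(s)$ to $\theta(t)\circ\Phi_I(t)$. Compare the backward stochastic characteristics with the flow of $w_I$, using (3.2) and Gronwall's inequality. This gives:
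$$T^I_{s,t}\text{ is a Markov operator of range }C\sqrt n\,r_j .\tag{3.3}$$

Let $B_I$ be this operator across all of $I$, and let $K_i$ be this operator across $J_i$. Then
$$B_I=U_{n+1}\cdots U_0,\qquad U_0=B_{I_0},\quad U_i=B_{I_i^+}K_iB_{I_i^-},\quad U_{n+1}=B_{I_{n+1}} .$$
For $0\le i\le n+2$ write $\Pi_i=U_{i-1}\cdots U_0$, so that $\Pi_0=1$ and $\Pi_{n+2}=B_I$.

To describe $K_i$, let $\Xi(t)$ be the flow of $v_{J_i}$ started at $\min J_i$. Then $Z(t)=\Phi_I(t)\circ\Xi(t)$ is a flow of $w_I+u_{J_i}$, and $\operatorname{Lip}Z^{\pm1}\le CA$. On the $\iota$-th filler $I'_\iota$ we have $Z(t)=\Phi_{I'_\iota}(t)\circ Z_\iota$, where $Z_\iota$ is the value of $Z$ at the midpoint. With $V_\iota f=f\circ Z_\iota$, it follows that
$$K_i=\Sigma_i\,F_M\cdots F_1,\qquad F_\iota=V_\iota B_{I'_\iota}V_\iota^{-1},\qquad\Sigma_if(x)=f\big(x-D_j\sin(\nu_jx_{i+1})\mathbf e_i\big).\tag{3.4}$$

## 4. Renormalization

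Let $j_0$ be the largest $j$ with $\sigma_j^{1+\alpha}\ge\kappa$, and put $j_*=j_0+k+a+2$. Then:

* $\sigma_j\le r_j\le\sqrt2\,\sigma_j$ for $j\le j_0$;
* $r_j^2\asymp\kappa\tau_j$ for $j>j_0$;
* $N^k\sigma_{j_*}^{1+\alpha}\le\eta\kappa$.

Let $\mathcal J(s)=\frac1{2\pi}\int_0^{2\pi}e^{\mathrm is\sin y}dy$ be the Bessel function of order zero. Its Taylor expansion, the bound $|\mathcal J|<1$ away from $0$, and its decay $O(|s|^{-1/2})$ give
$$\mathcal J(s)^2\le(1+cs^2)^{-1/2},\qquad|\mathcal J'(s)|\le|s| .\tag{4.1}$$
At level $j$, let $\bar\Sigma_i$ be the Fourier multiplier $\mathcal J(D_j\xi_i)$. It is the average of $\Sigma_i$ over the phase of the sine. Define the *model operators*
$$G_j=e^{\kappa\tau_j\Delta}\quad(j\ge j_*),\qquad G_j=G_{j+1}^{2n+2}\,\bar\Sigma_1\cdots\bar\Sigma_n\quad(j<j_*).$$

For $j<j_*$, put $\bar U_0=\bar U_{n+1}=G_{j+1}$, $\bar U_i=G_{j+1}\bar\Sigma_iG_{j+1}$, and $\bar\Pi_i=\bar U_{i-1}\cdots\bar U_0$. For $j\ge j_*$, let $\bar\Pi_i$ be the heat operator over the same time interval as $\Pi_i$. In both cases $\bar\Pi_{n+2}=G_j$.

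**Lemma 4.1.** *At level $j$, each $\bar\Pi_i$ is convolution with a symmetric probability measure of variance at most $Cr_j^2$. In particular, $[G_j-1]_{r_j}\le C$. Moreover:*

1. *$|\widehat G_j(\xi)|\le(1+cr_j^2|\xi|^2)^{-1/2}$;*
2. *$|\widehat G_{j+1}(\xi)|\le\eta$ for $|\xi|\ge\nu_j/2$;*
3. *$\|\nabla\bar\Pi_if\|_q\le Cr_j^{-1}\omega_q(f,r_j)$ for $i\in\{n+1,n+2\}$ and every $q$.*

*Proof.* The variance is at most $2d\kappa\tau_j+\sum_{l\ge j}N^{l-j}\sigma_l^2\le Cr_j^2$.

If $j>j_0$, then $\bar\Pi_{n+1}$ and $G_j$ contain a factor $e^{c\kappa\tau_j\Delta}$, because $j_*-j_0\le C$. This gives 1 and 3 for these $j$.

If $j<j_*$, they contain the factor $\bar\Sigma_1\cdots\bar\Sigma_n$. By (4.1), its symbol is at most
$$(1+c\sigma_j^2|\xi|^2/n)^{-n/(4d)}$$
in absolute value. This gives 1 for $j\le j_0$. Applied at level $j+1$, it bounds $|\widehat G_{j+1}|$ by $e^{-cL^2}\le\eta$ on $|\xi|\ge\nu_j/2$. When $j+1\ge j_*$, the heat symbol obeys the same bound. This proves 2.

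For $j\le j_0$, the kernel of $\bar\Sigma_1\cdots\bar\Sigma_n$ is the tensor product of $d$ copies of a density $\psi$, dilated by $D_j$, with $\hat\psi=\mathcal J^{n/d}$. Plancherel and (4.1) give $\|\psi'\|_2^2\le Cn^{-3/2}$ and $\|x\psi'\|_2^2\le Cn^{-1/2}$. Hence
$$\|\psi'\|_1\le C\|\psi'\|_2^{1/2}\|x\psi'\|_2^{1/2}\le Cn^{-1/2}.$$
The gradient of the kernel therefore has $L^1$ norm at most $C/\sigma_j$, which gives 3. ∎

The main estimate is the following.

**Proposition 4.2.** *For all $j\ge0$,*
$$\delta_j:=\sup_{I\text{ of level }j}[B_I-G_j]_{r_j}\le\varepsilon .$$

*Proof.* **Step 1: levels $j\ge j_*$.** For a kick $J$ of level $l$, we have $v_J\cdot\nabla=\operatorname{div}(\Omega_J\nabla)$ with $\Omega_J$ skew-symmetric and
$$|\Omega_J|\le \frac{CD_l}{\nu_l|J|}\le CN^k\sigma_l^{1+\alpha}.$$
A volume-preserving change of variables $\Phi$ transforms the coefficient matrix $\mathbf a$ of a divergence-form operator into $(\nabla\Phi)^{-1}(\mathbf a\circ\Phi)(\nabla\Phi)^{-T}$. So $u_J$ has a representation of the same kind, with the same bound. The sum of these bounds over $l\ge j_*$ is at most $C\eta\kappa$. By (3.2), $\vartheta=\theta\circ\Phi_I$ therefore solves
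$$\partial_t\vartheta=\kappa\operatorname{div}(\mathbf a\nabla\vartheta),\qquad|\mathbf a-\mathrm{Id}|\le C\eta .$$

Fix $[s,t]\subset I$ and let $\vartheta(s)=f$. Let $\bar\vartheta$ solve the heat equation with the same datum, and let $\phi$ solve the backward heat equation with $\phi(t)=g$. By Plancherel,
$$\kappa\int_s^t\|\nabla\bar\vartheta\|_2^2\le|f|_{r_j}^2,\qquad\kappa\int_s^t\|\nabla\phi\|_2^2\le|g|_{r_j}^2 .$$
The energy estimate gives $\|\nabla(\vartheta-\bar\vartheta)\|_{L^2_{t,x}}\le C\eta\|\nabla\vartheta\|_{L^2_{t,x}}$, so $\kappa\int_s^t\|\nabla\vartheta\|_2^2\le4|f|_{r_j}^2$. Since
$$\langle\vartheta(t)-\bar\vartheta(t),g\rangle=-\kappa\int_s^t\langle(\mathbf a-\mathrm{Id})\nabla\vartheta,\nabla\phi\rangle,$$
we obtain
$$[T^I_{s,t}-e^{\kappa(t-s)\Delta}]_{r_j}\le C\eta .\tag{4.2}$$

Now let $j<j_*$, and assume that $\delta_l\le\varepsilon$ for all $l>j$. Write
$$G=G_{j+1},\qquad\hat r=r_{j+k},\qquad r=r_{j+1},\qquad\varrho=\max(r,D_j),\qquad R=r_j .$$
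Then $R\asymp\sqrt n\,\varrho$, $r/\varrho\ge\lambda^{-1}$ and $\hat r/r\le\Lambda^{-5}$. In Steps 2 and 3 we fix $1\le i\le n$ and write $U_i=B^+KB^-$, $\Sigma=\Sigma_i$ and $B^\pm=G+E^\pm$.

**Step 2: the fillers are negligible.** By the induction hypothesis and Lemma 4.1, $[B_{I'_\iota}-1]_{\hat r}\le C$. Hence
$$[F_\iota-1]_{\hat r}\le CA^2,\qquad\|(F_\iota-1)f\|_2\le CA|f|_{\hat r},$$
and the same holds for $F_\iota^*$. By telescoping, every product $F$ of consecutive $F_\iota$ satisfies
$$|Ff|_{\hat r}+|F^*f|_{\hat r}\le CMA|f|_{\hat r}.\tag{4.3}$$
Put $X=K-\Sigma$. By (3.4), $X$ is the sum over $\iota$ of the terms $\Sigma F_M\cdots F_{\iota+1}(F_\iota-1)$. Thus
$$[X]_{\hat r}\le CM^2A^4\le\Lambda^2,\qquad\|X\|_{L^2\to L^2}\le2 .$$
Lemma 4.1 gives $|Gf|_{\hat r}\le C(\hat r/r)|f|_r$. Consequently $[GXG]_r\le\eta$ and $\|XGf\|_2+\|X^*Gf\|_2\le\eta|f|_r$. Expanding $B^\pm=G+E^\pm$ and using $\varepsilon^2\le\eta$, we get
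$$[B^+XB^-]_r\le C\eta,\qquad\|XB^-f\|_2+\|(B^+X)^*f\|_2\le C\varepsilon|f|_r .\tag{4.4}$$

**Step 3: one kick.** Let $\{E\}$ denote the least constant such that
$$|\langle Ef,g\rangle|\le\{E\}\big(|f|_\varrho|g|_r+|f|_r|g|_\varrho\big).$$
We claim that
$$\{U_i-\bar U_i\}\le C(\delta_{j+1}+\eta).\tag{4.5}$$
This is immediate for $i=0$ and $i=n+1$. For the other indices, decompose
$$U_i-\bar U_i=B^+XB^-+E^+\Sigma B^-+G\Sigma E^-+G(\Sigma-\bar\Sigma)G .$$
The first term is controlled by (4.4).

Taking the Fourier transform in $x_i$ gives $\|\Sigma f-f\|_2\le2|f|_{D_j}$, and the same bound holds for $\Sigma^*$ and $\bar\Sigma$. Hence
$$|\Sigma B^-f|_r+|(B^+\Sigma)^*f|_r+|\Sigma^*Gf|_r\le C|f|_\varrho .\tag{4.6}$$
So the second and third terms contribute at most $C\delta_{j+1}$.

For the last term, let $P$ project onto the frequencies $|\xi|<\nu_j/2$. The operator $\Sigma-\bar\Sigma$ shifts frequencies by nonzero multiples of $\nu_j\mathbf e_{i+1}$. Together with Lemma 4.1 and $r\nu_j\ge2$, this gives
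$$P(\Sigma-\bar\Sigma)P=0,\qquad\|(1-P)Gf\|_2\le\eta|f|_r .\tag{4.7}$$
Therefore
$$\langle(\Sigma-\bar\Sigma)Gf,Gg\rangle=\langle(\Sigma-\bar\Sigma)Gf,(1-P)Gg\rangle+\langle(1-P)Gf,(\Sigma-\bar\Sigma)^*PGg\rangle .$$
It follows that $\{G(\Sigma-\bar\Sigma)G\}\le4\eta$, which proves (4.5).

**Step 4: many kicks.** Telescoping and (4.5) give
$$\|(\Pi_i-\bar\Pi_i)f\|_2\le Cn\varepsilon|f|_\varrho\qquad(0\le i\le n+2).\tag{4.8}$$
The product of any $2d$ consecutive operators among $\bar U_1,\dots,\bar U_n$ has symbol at most $(1+c\varrho^2|\xi|^2)^{-1/2}$ in absolute value. This follows from (4.1) if $\varrho=D_j$, and from Lemma 4.1 if $\varrho=r$.

So for $i>2d$ the symbol of $\bar\Pi_i$ is at most $(1+ci\varrho^2|\xi|^2)^{-1/2}$. Since $R\asymp\sqrt n\,\varrho$, this gives $\|\nabla\bar\Pi_if\|_2\le C\varrho^{-1}i^{-1/2}|f|_R$. Combining with (4.8),
$$|\Pi_if|_\varrho\le Ci^{-1/2}|f|_R,\qquad|\Pi_if|_r\le C\,\frac r\varrho\,i^{-1/2}|f|_R\qquad(i>2d).\tag{4.9}$$
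For $i\le2d$ both quantities are at most $C|f|_R$. The same argument gives these bounds for $(U_{n+1}\cdots U_{i+1})^*$, with $n+1-i$ in place of $i$.

Let $(\tilde U_i)$ be any other sequence whose partial products obey these bounds. We have
$$B_I-\tilde U_{n+1}\cdots\tilde U_0=\sum_{i=0}^{n+1}\tilde U_{n+1}\cdots\tilde U_{i+1}(U_i-\tilde U_i)\Pi_i .$$
The $4d+2$ terms nearest the two ends each gain a factor $Cn^{-1/2}$. The other terms gain $C(r/\varrho)\,i^{-1/2}(n+1-i)^{-1/2}$, and these factors sum to at most $Cr/\varrho$. Thus
$$[B_I-\tilde U_{n+1}\cdots\tilde U_0]_R\le C\Big(n^{-1/2}+\frac r\varrho\Big)\max_i\{U_i-\tilde U_i\}.\tag{4.10}$$

Take $\tilde U_i=\bar U_i$. For $j_0\le j<j_*$ we get $\delta_j\le C(\delta_{j+1}+\eta)$. There are only $k+a+2$ such levels. By (4.2), $\delta_j\le C'\eta$ on all of them, with $C'$ independent of $n$.

For $j<j_0$ we have $r/\varrho\le\sqrt{2n}/\lambda\le n^{-1/2}$, so
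$$\delta_j\le Cn^{-1/2}(\delta_{j+1}+\eta).$$
For large $n$ this preserves the bound $C'\eta$. Since $C'\eta\le\varepsilon$, the induction closes. ∎

All the displayed estimates of this proof now hold unconditionally at their respective levels.

## 5. Three consequences

### 5.1 Growth of gradients

In this subsection the integrability exponent is either $2$ or $p$, and we omit it. Define
$$\mathsf s_j(f)=\frac{\omega(f,r_j)}{r_j},\qquad\mathcal N_j(f)=\sup_{l\ge j}H^{j-l}\mathsf s_l(f).$$
The quantity $\mathsf s_j(f)$ is the slope of $f$ seen at level $j$. It is nondecreasing in $j$, and $\mathcal N_{j+1}\le H\mathcal N_j$.

By (4.2), (4.8), (3.3) and Lemma 2.1(ii), every block of level $j$ satisfies
$$\|(\Pi_i-\bar\Pi_i)f\|\le Cn(n\varepsilon)^{1/p}\omega(f,r_j)\le\lambda^{-1}\omega(f,r_j)\le r_{j+1}\mathsf s_j(f).$$
With Lemma 4.1 this gives $\mathsf s_j(B_If)\le2\mathsf s_j(f)$, and
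$$\mathsf s_{j+1}(\Pi_if)\le2\mathsf s_{j+1}(f)\quad\text{for all }i,\qquad\mathsf s_{j+1}(\Pi_if)\le C_1\mathsf s_j(f)\quad\text{for }i\ge n+1 .\tag{5.1}$$
Since $B_I=B_{I_{n+1}}\Pi_{n+1}$, induction on $l-j$ gives
$$\mathsf s_l(B_If)\le2C_1^{\,l-j}\mathsf s_j(f)\quad(l\ge j),\qquad\text{and hence}\quad\mathcal N_j(B_If)\le2\mathsf s_j(f).\tag{5.2}$$

Given a solution $\theta$ and a block $I$ of level $j$ in its time domain, set
$$f_I=\theta(\min I)\circ\Phi_I(\min I),\qquad\mathcal N(I)=\mathcal N_j(f_I),\qquad y_i=\mathsf s_{j+1}(\Pi_if_I).$$
By (5.1), $y_i\le2H\mathcal N(I)$.

**Lemma 5.1.** *The children $I'$ of $I$ satisfy:*

* *$\mathcal N(I')\le2H\mathcal N(I)$ if $I'$ is one of the first two children;*
* *$\mathcal N(I')\le CAy_i$ if $I'$ is $I_i^+$ or the child following it;*
* *$\mathcal N(I')\le2H^k\mathcal N(I)$ if $I'$ is a filler.*

*Consequently, if $I'$ has level $j'$ and $\beta_1=(1-\alpha)(\gamma-4\mu)/2$, then*
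$$\sigma_{j'}^{1-\beta_1}\mathcal N(I')\le\sigma_j^{1-\beta_1}\mathcal N(I).\tag{5.3}$$

*Proof.* The first assertion follows from (5.2) and $\mathcal N_{j+1}\le H\mathcal N_j$.

Fix a kick $J_i$. Put $y=y_i$, $\phi_0=B_{I_i^-}\Pi_if_I$ and $\phi_\iota=F_\iota\cdots F_1\phi_0$. By (5.2),
$$\mathcal N_{j+1}(\phi_0)\le2y,\qquad\mathcal N_{j+k}(\phi_0)\le Cy .$$
We have $\|(F_\iota-1)\phi_0\|\le C\sqrt nA\,\omega(\phi_0,r_{j+k})$. For exponent $p$ this follows from (3.3) and Lemma 2.1(i), and for exponent $2$ from Proposition 4.2. Telescoping gives
$$\|\phi_\iota-\phi_0\|\le\Lambda r_{j+k}\,y .$$
Applying (5.2) to the $\iota$-th filler gives, for $\iota\ge1$,
$$\mathcal N_{j+k}(\phi_\iota)\le CA^2\mathsf s_{j+k}(\phi_{\iota-1})\le CA^2\Lambda y .$$
The datum of the $\iota$-th filler is $V_\iota^{-1}\phi_{\iota-1}$. Its $\mathcal N_{j+k}$ seminorm is at most $CA^3\Lambda y\le H^{k-1}y$. This proves the third assertion.

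The last display also gives $H^{j+1-l}\mathsf s_l(\phi_M)\le y$ for $l\ge j+k$. For $j<l<j+k$, use $r_{j+k}/r_l\le H^{l-j-k}$ to get
$$H^{j+1-l}\mathsf s_l(\phi_M)\le2y+\Lambda H^{1-k}y\le3y .$$
Thus $\mathcal N_{j+1}(\phi_M)\le3y$. The datum of $I_i^+$ is $\Sigma_i\phi_M$, so $\mathcal N(I_i^+)\le CAy$. The bound for the next child follows from (5.2).

In all cases $\mathcal N(I')\le(CAH)^{j'-j}\mathcal N(I)$. Since $CAH/\lambda\le Cn^{\mu-\gamma/2}\le\lambda^{-\beta_1}$, we obtain (5.3). ∎

### 5.2 The coarse scales forget the diffusivity

**Lemma 5.2.** *Let $0<\tilde\kappa\le\kappa$, and mark the operators for $\tilde\kappa$ with a tilde. For $j\le j_0=j_0(\kappa)$,*
$$\tilde\delta_j:=\sup_{I\text{ of level }j}[B_I-\tilde B_I]_{r_j}\le C\,2^{-(j_0-j)/k}.$$

*Proof.* For $j\le j_0$, the lengths $r_j$ for the two diffusivities agree up to a factor $\sqrt2$. In particular $\tilde\delta_j\le C$.

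Let $j\le j_0-k$, and use the notation of §4. Telescoping (3.4) and using (4.3) gives
$$[K-\tilde K]_{\hat r}\le CM^3A^5\,\tilde\delta_{j+k}\le\Lambda^3\tilde\delta_{j+k}.$$
By (5.2), $|B^-f|_{\hat r}\le C(\hat r/r)|f|_r\le\Lambda^{-3}|f|_r$. Also $|(\tilde B^+)^*g|_{\hat r}\le C|g|_r$. By (4.4) and (4.6),
$$|KB^-f|_r+|(\tilde B^+\tilde K)^*f|_r\le C|f|_\varrho .$$
Apply these bounds to
$$U_i-\tilde U_i=(B^+-\tilde B^+)KB^-+\tilde B^+(K-\tilde K)B^-+\tilde B^+\tilde K(B^--\tilde B^-).$$
They give $\{U_i-\tilde U_i\}\le C(\tilde\delta_{j+1}+\tilde\delta_{j+k})$, which is also clear for $i=0,n+1$. Now (4.10) yields
$$\tilde\delta_j\le Cn^{-1/2}(\tilde\delta_{j+1}+\tilde\delta_{j+k})\le\tfrac12\max(\tilde\delta_{j+1},\tilde\delta_{j+k}).$$
Downward induction finishes the proof. ∎

### 5.3 Large gradients are short-lived

This subsection is used only for Theorem 3, and the exponent is $2$. Put $n_1=\lceil nH/L^2\rceil<n$. For a block $I$ of level $j$, define
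$$\mathcal N^\flat(I)=\max_{n_1\le i\le n+1}y_i,\qquad\mathcal V(I)=\mathcal N^\flat(I)+L^{-2}\mathcal N(I).$$
By (5.1), $\mathcal N^\flat(I)\le2\mathsf s_{j+1}(f_I)$ and $\mathcal V(I)\le3H\mathcal N(I)$.

**Lemma 5.3.** *Let $\Gamma=nH^3AL^{-2}$. If $I$ has level $j\le j_0$, then*
$$\sum_{I'\text{ child of }I}\Gamma^{-\operatorname{level}(I')}\,\mathcal V(I')\le\Gamma^{-j}\,\mathcal V(I).$$

*Proof.* Fix a kick $J_i$ and put $\phi=\Pi_if_I$. Let $\Pi^+_\iota$ be the partial products of the block $I_i^+$. In the notation of §4, we claim that
$$\mathsf s_{j+2}(\Pi_\iota^+KB^-\phi)\le Cy_i\qquad(n_1\le\iota\le n+2).\tag{5.4}$$

By Proposition 4.2, (4.4) and (4.8), replacing $\Pi^+_\iota KB^-\phi$ by $\bar\Pi^+_\iota\Sigma G\phi$ costs at most $Cn\lambda\varepsilon|\phi|_r$ in $L^2$. On $|\xi|\ge\nu_j/2$, the symbol of $\bar\Pi^+_\iota$ is at most
$$(1+cL^2/n)^{-cn_1}\le e^{-cH}\le\eta .$$
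So by (4.7), replacing $\Sigma$ by $\bar\Sigma$ costs at most a further $C\eta\lambda|\phi|_r$. The total cost is at most $r_{j+2}\,y_i$. Finally,
$$\|\nabla\bar\Pi^+_\iota\bar\Sigma G\phi\|_2\le\|\nabla G\phi\|_2\le Cy_i .$$
This proves (5.4).

By (5.4), both $I_i^+$ and the child following it have $\mathcal N^\flat\le Cy_i$. By Lemma 5.1 and $A\ge L^2$, they have $\mathcal V\le CAL^{-2}y_i$. Moreover,
$$\sum_{i=1}^ny_i\le2Hn_1\mathcal N(I)+n\mathcal N^\flat(I)\le CnH^2\mathcal V(I).$$
The first two children have $\mathcal V\le CH^2L^2\mathcal V(I)\le CnH^2\mathcal V(I)$. Hence the sum of $\mathcal V$ over the ordinary children is at most
$$CnH^2AL^{-2}\mathcal V(I)\le\tfrac12\Gamma\mathcal V(I).$$
The sum over the fillers is at most $6nMH^{k+1}L^2\mathcal V(I)$. This is at most $\frac12\Gamma^k\mathcal V(I)$, because $\Gamma\ge nH^3$ and $k\ge m+3$. ∎

## 6. Proof of Theorem 1

**We now fix $n$, and constants may depend on it.** Let $\mathcal P_l$ be the family of maximal blocks of level at least $l$. These blocks tile $\mathbb R$, and their levels lie in $[l,l+k)$. Put $t=s+h$.

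We need one elementary estimate. Suppose two paths satisfy $dx=u\,dt+d\mathsf w$ and $dx'=u\,dt+d\mathsf w'$ on an interval of length $h$. Then
$$\sup\operatorname{dist}(x,x')\le C\Big(\inf\operatorname{dist}(x,x')+\sup|\mathsf w-\mathsf w'|+h^{1/(1-\alpha)}\Big).\tag{6.1}$$
Indeed, the supremum $z$ on the left satisfies $z\le\inf\operatorname{dist}(x,x')+2\sup|\mathsf w-\mathsf w'|+Chz^\alpha$.

In particular, suppose a particle starts within $\rho$ of an integral curve of $u$. Then it stays within $Y\rho$ of that curve for time $h$, except with probability $Ce^{-cY^2}$. This holds forward and backward in time. We call it the *tail bound*.

### Proof of (b)

*Scales above the dissipation length.* Suppose that $I\in\mathcal P_j$ and its predecessor in $\mathcal P_j$ both lie in $[s,\infty)$. Apply (5.2) to the predecessor, and change frames using (3.2). For either exponent this gives
$$\mathcal N(I)\le Cr_j^{-1}\|f\| .\tag{6.2}$$

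Let $j$ be minimal with $\tau_j\le h/8$, so that $r_j\asymp\rho$. Let $t'\in[s+h/2,t]$ and $j\le l\le j_0$. Choose $I\in\mathcal P_j$ and $I'\in\mathcal P_l$ with $t'\in I'\subset I$. By (3.3), Lemma 2.1(i), (5.3) and (6.2),
$$\omega_p(\theta(t'),\sigma_l)\le C\sigma_l\,\mathcal N(I')\le C(\sigma_l/\sigma_j)^{\beta_1}\|f\|_p .$$
Put $\ell=\kappa^{1/(1+\alpha)}\asymp\sigma_{j_0}$ and $r_*=\min(\ell,\rho)$. We obtain
$$\omega_p(\theta(t'),r)\le C(r/\rho)^{\beta_1}\|f\|_p\qquad(r\ge r_*).\tag{6.3}$$
This bound is trivial for $r\ge c\rho$, which covers the case $j>j_0$.

*Scales below the dissipation length.* Let $h_*=\min(h/2,\ell^{1-\alpha})$, so that $\sqrt{\kappa h_*}\asymp\rho_\kappa(h_*)\asymp r_*$. We claim that
$$\|\nabla T^\kappa_{t-h_*,t}\,g\|_\infty\le Cr_*^{-1-d/p}\omega_p(g,r_*).\tag{6.4}$$

Center coordinates on an integral curve $x(\cdot)$ of $u$ ending at a given point at time $t$. Rescale time by $h_*$ and space by $\sqrt{\kappa h_*}$. The equation becomes $\partial_t\vartheta+\mathbf b\cdot\nabla\vartheta=\Delta\vartheta$, with $|\mathbf b|\le C$ on $\mathcal Q=(-1,0)\times B_1$. Since $p>d+2$, the interior $W^{2,1}_p$ estimate [L, Ch. VII] and Sobolev embedding give
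$$|\nabla\vartheta(0,0)|\le C\|\vartheta-c_0\|_{L^p(\mathcal Q)}$$
for every constant $c_0$.

Write $g=g_0+g_1$, where $g_1$ is the mollification of $g$ at scale $r_*$. Then
$$\|g_0\|_p+r_*^{1+d/p}\|\nabla g_1\|_\infty\le C\omega_p(g,r_*).$$
For $g_0$, take $c_0=0$ and use $L^p$ contractivity. For $g_1$, take $c_0=g_1(x(t-h_*))$; then (6.1) gives $|\vartheta-c_0|\le Cr_*\|\nabla g_1\|_\infty$ on $\mathcal Q$. This proves (6.4).

*The Hölder estimate.* Put $\beta_2=\beta_1-d/p$, so that $\beta_2>\beta$. The Littlewood–Paley piece of $\theta(t)$ at frequency $1/r$ is bounded in $L^\infty$ by $Cr^{\beta_2}\rho^{-\beta_1}\|f\|_p$. For $r\ge r_*$ this follows from (6.3) and Bernstein's inequality. For $r<r_*$ it follows from (6.4), with (6.3) applied at time $t-h_*$. Hence
$$\|Tf\|_\infty+\rho^{\beta_2}[Tf]_{C^{\beta_2}}\le C\rho^{-d/p}\|f\|_p ,$$
where the supremum is bounded by comparison with averages over balls of radius $\rho$.

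*The kernel.* Time reversal gives $\|T\|_{L^1\to L^{p'}}\le C\rho^{-d/p}$. By interpolation, the same bound holds from $L^{q_1}$ to $L^{q_2}$ whenever $1/q_1-1/q_2=1/p$. Dividing $[s,t]$ into $p$ equal parts gives $\|T\|_{L^1\to L^\infty}\le C\rho^{-d}$.

Now divide $[s,t]$ in half and apply the Hölder estimate on the second half, and do the same for $T^*$. We find that $T$ has a kernel $T(x,y)$ with
$$0\le T(x,y)\le C\rho^{-d},\qquad[T(\cdot,y)]_{C^{\beta_2}}+[T(x,\cdot)]_{C^{\beta_2}}\le C\rho^{-d-\beta_2}.$$
This proves (b) for $q=1$.

If $\operatorname{dist}(x,x')\le\rho$, the tail bound gives, for every $Y\ge1$,
$$\|T(x,\cdot)-T(x',\cdot)\|_1\le CY^d\big(\operatorname{dist}(x,x')/\rho\big)^{\beta_2}+Ce^{-cY^2}.$$
Taking $Y$ to be a small power of $\rho/\operatorname{dist}(x,x')$ proves (b) for $q=\infty$. The other exponents follow by interpolation.

### Proof of (a)

The kernel $Q(y,y')=\int T(x,y)T(x,y')\,dx$ of $T^*T$ is symmetric and has unit marginals. Hence
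$$\|f\|_2^2-\|Tf\|_2^2=\frac12\iint Q(y,y')\,|f(y)-f(y')|^2\,dy\,dy' .\tag{6.5}$$
The function $T(\cdot,y)$ is the density of a particle started at $y$. By the tail bound, half of its mass lies in a ball of radius $C\rho$. Cauchy–Schwarz gives $Q(y,y)\ge c\rho^{-d}$. The Hölder bound on the kernel then gives
$$Q(y,y')\ge c\rho^{-d}\qquad\text{whenever }\operatorname{dist}(y,y')\le c\rho .$$
Since $S_2(f,c\rho)\asymp S_2(f,\rho)$, this proves the lower bound.

If $\operatorname{dist}(y,y')\ge C\rho$, then by (6.1) integral curves from $y$ and $y'$ end at distance at least $c\operatorname{dist}(y,y')$. Every $x$ is at least half that far from one of the two endpoints. The tail bound and the bound $T(x,y)\le C\rho^{-d}$ therefore give, for all $y,y'$,
$$Q(y,y')\le C\rho^{-d}\exp\big(-c\operatorname{dist}(y,y')^2/\rho^2\big).$$
Since $\|f(\cdot+z)-f\|_2\le C(1+|z|/\rho)|f|_\rho$, the upper bound follows.

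### Proof of (c)

Let $\mathcal R=\mathbb E\operatorname{dist}(X_t,Y_t)^2$. By (6.1),
$$\mathcal R\le C\big(\operatorname{dist}(x,y)^2+\rho^2\big),\qquad\operatorname{dist}(x,y)^2\le C(\mathcal R+\rho^2).$$
Independence and the density bound give $\mathbb P(\operatorname{dist}(X_t,Y_t)\le\delta\rho)\le C\delta^d$. So $\mathcal R\ge c\rho^2$. These three inequalities prove (c).

### Proof of (d)

Let $\tilde\kappa\le\kappa$, and let $j$ again be minimal with $\tau_j\le h/8$. Take $j\le l\le j_0-k$. Let $s'$ and $t'$ be the first and last endpoints of blocks of $\mathcal P_l$ in $[s,t]$.

The interval $[s',t']$ consists of at most $CN^{l-j}$ such blocks. The changes of frame between them are $L^2$ isometries that do not depend on the diffusivity. By Lemma 5.2,
$$\|T^\kappa_{s',t'}-T^{\tilde\kappa}_{s',t'}\|_{L^2\to L^2}\le CN^{l-j}\,2^{-(j_0-l)/k}.$$

The interval $[t',t]$ lies in one block $I\in\mathcal P_l$, and $T^I_{t',t}$ has range $C\sigma_l$ for either diffusivity. Replace this operator by the identity, keeping the changes of frame. By (b), this changes the solution operator from $s'$ to $t$ by at most $C(\sigma_l/\sigma_j)^\beta$ on $L^\infty$. The change is at most $2$ on $L^1$, so it is at most $C(\sigma_l/\sigma_j)^{\beta/2}$ on $L^2$. Time reversal handles $[s,s']$ in the same way. Therefore
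$$\|T^\kappa_{s,t}-T^{\tilde\kappa}_{s,t}\|_{L^2\to L^2}\le C\lambda^{-\beta(l-j)/2}+CN^{l-j}\,2^{-(j_0-l)/k}.$$

Choose $l-j$ to be the integer part of a small fixed multiple of $j_0-j$. The right side is then at most $Ce^{-c(j_0-j)}$. This last bound is trivial when $j_0-j\le C$, so it holds in all cases. Since
$$\lambda^{-(1+\alpha)(j_0-j)}\asymp\kappa\,h^{-(1+\alpha)/(1-\alpha)},$$
the operators are Cauchy as $\kappa\to0$, with the stated rate. Longer time intervals are handled by composition. The weak formulation of the equation and the bounds (a) and (b) pass to the limit. ∎

## 7. Structure functions

**Proof of Corollary 2.** Given $r\le1$, choose $h$ with $\rho_\kappa(h)=r$. Then $h\asymp\min\{r^{1-\alpha},r^2/\kappa\}$. By (a), $\|T^\kappa_{s,t}f\|_2$ decays exponentially, so $\Theta$ is well defined. Apply (a) on $[t,t+h]$ and integrate over $t$:
$$\int_s^\infty S_2(T^\kappa_{s,t}f,r)\,dt\asymp\int_s^{s+h}\|T^\kappa_{s,t}f\|_2^2\,dt .\tag{7.1}$$
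This proves (i).

Choose $r_0$ so that $S_2(f,r)\le c\|f\|_2^2$ for $r\le r_0$, with $c$ small. By (a), the right side of (7.1) is then comparable to $h\|f\|_2^2$. The Itô isometry and periodicity give
$$\int_0^1\mathbb E\,S_2(\Theta(t),r)\,dt=\int_0^1\!\!\int_s^\infty S_2(T^\kappa_{s,t}f,r)\,dt\,ds .$$
This proves the first claim in (ii).

Normalize $\|f\|_2=1$ and write $e(\xi)=\int_0^1\mathbb E|\widehat\Theta(t,\xi)|^2dt$. We have shown that
$$\sum_\xi\min(1,|\xi|^2/R^2)\,e(\xi)$$
is at most $CR^{\alpha-1}$ for all $R\ge1$, and at least $cR^{\alpha-1}$ in the stated range. Apply the upper bound at $R/C_0$ and at $C_0R$. It shows that the modes outside the shell contribute at most $C(C_0^{-1-\alpha}+C_0^{\alpha-1})R^{\alpha-1}$. Taking $C_0$ large proves the second claim. ∎

**Proof of Theorem 3.** Let $\mathcal E(t)=\|\theta(t)\|_2^2$ and $\mathcal D=-d\mathcal E$. By (a) and (b), $\mathcal E$ is locally $\gamma_-$-Hölder on $(s,\infty)$. So $\mathcal D$ vanishes on sets of dimension less than $\gamma_-$.

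Put $\gamma_1=\gamma+8\mu<\gamma_+$. Since $n$ is large, $\Gamma/\lambda=2n^{\gamma/2+3\mu}\le N^{\gamma_1/2}$. Fix a compact interval in $(s,\infty)$. In the sums below, $I$ ranges over the blocks of $\mathcal P_l$ that meet this interval.

For $\kappa>0$, start from (6.2) at a fixed, sufficiently fine level, and iterate Lemma 5.3. This gives $\sum_I\mathcal N(I)\le C\Gamma^l$ for all large $l\le j_0$, uniformly in $\kappa$. By (a), the variance dissipated in $I$ is at most $C\sigma_l^2\mathcal N(I)^2$. Letting $\kappa\to0$, we obtain for all large $l$
$$\sum_I\mathcal D(I)^{1/2}\le C\tau_l^{-\gamma_1/2}.\tag{7.2}$$

The blocks with $\mathcal D(I)\le\tau_l^{\gamma_+}$ have total mass at most $C\tau_l^{(\gamma_+-\gamma_1)/2}$, which is summable in $l$. There are at most $C\tau_l^{-\gamma_+}$ other blocks. By Borel–Cantelli, $\mathcal D$-almost every time lies in one of these other blocks for all large $l$. The set of such times has dimension at most $\gamma_+$. This proves (i).

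For (ii), put $h=r^{1-\alpha}$ and $X(t)=S_2(\theta(t),r)^{1/2}$. By (a), $X(t)^2\asymp\mathcal D([t,t+h])$ and $\mathcal E(t_1)>\mathcal E(t_2)$. Since $\mathcal E$ is continuous,
$$\int_{t_1}^{t_2}X^2\,dt\asymp h\qquad\text{for small }h .$$
By (b), $S_q(\theta(t),r)\le Cr^{\beta(q-2)}X(t)^2$ on $[t_1,t_2]$. This gives the upper bound.

Choose $l$ with $\tau_l\asymp h$. Each interval $[t,t+h]$ meets boundedly many blocks of $\mathcal P_l$, so (7.2) gives $\int_{t_1}^{t_2}X\,dt\le Ch^{1-\gamma_1/2}$. By the inequalities of Jensen and Hölder,
$$\int_{t_1}^{t_2}S_q(\theta(t),r)\,dt\ge\int_{t_1}^{t_2}X^q\,dt\ge\frac{\big(\int_{t_1}^{t_2}X^2\,dt\big)^{q-1}}{\big(\int_{t_1}^{t_2}X\,dt\big)^{q-2}}\ge c\,h^{1+\gamma_1(q-2)/2}\ge c\,r^{\zeta_q(\gamma_+)} .$$
This is the lower bound. ∎
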